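# Reductions of Hecke Orbits and Arbitrary Hypersurfaces of Hilbert Modular Varieties

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $F$ be a totally real field of degree $g\ge 2$. Let $A$ be a $g$-dimensional abelian variety over a number field with real multiplication by $F$, and let $D$ be any hypersurface of the Hilbert modular variety of $F$. We prove that, for infinitely many primes $v$, the reduction of $A$ at $v$ is $F$-linearly isogenous to a point of the reduction of $D$. Nothing is assumed about $D$, about the endomorphisms of $A$, or about the reduction types of $A$. Shankar and Tang proved such a statement for certain special divisors when $g=2$; for $g\ge3$ there are no special divisors. The proof bounds, at every place, how closely Hecke translates of an algebraic point approach an arbitrary hypersurface.

**Key words:** Shimura varieties, integral models, Hecke orbits, real multiplication, heights, counting of rational points.

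**MSC 2020:** 11G10, 11G18, 11G50, 14G35, 14G40, 14K02.

**Contents.** §1. Introduction. §2. Preliminaries. §3. On rational points at which an analytic function is small. §4. Proof of 1.4. §5. Proof of 1.5. §6. Proof of 1.6 and complements. References.

## §1. Introduction

Throughout, $F$ is a totally real number field of degree $g\ge2$, with ring of integers $O$, different $\mathfrak d$ and set of embeddings $\Sigma=\mathrm{Hom}(F,\overline{\mathbb Q})$. An ideal of $O$ is *narrowly principal* if it has a totally positive generator. An *RM variety* is an abelian scheme of relative dimension $g$ with an action of $O$. Isogenies and polarizations of RM varieties are $O$-linear.

Let $K\subset\overline{\mathbb Q}$ be a number field containing every $\sigma(F)$. For each place $v$ of $K$ we fix an extension to $\overline{\mathbb Q}$. We normalize $|\cdot|_v$ to extend the usual absolute value of $\mathbb Q_v$, which is $\mathbb R$ or $\mathbb Q_p$. Let $\mathbb C_v$ be the completion of $\overline{\mathbb Q}$ at $v$, and put $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$.

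**1.1. A review of Hilbert modular varieties.** Let $\mathcal M$ be the stack over $\mathbb Z$ of principally polarized RM varieties. It is of finite type, and smooth away from the discriminant of $F$. Its complex points form $SL(O\oplus\mathfrak d^{-1})\backslash\mathbb H^g$.

Over $K$, the first de Rham cohomology of the universal RM variety is a sum of rank two bundles $H_\sigma$ with Hodge lines $\Omega_\sigma$, for $\sigma\in\Sigma$. A *Hilbert modular form* of weight $(k_\sigma)$ is a section of $\bigotimes\Omega_\sigma^{k_\sigma}$. The weights of a non-constant form are all positive [Fr, Ch. I].

Let $y$ be a geometric point of $\mathcal M_{\mathbb Q}$, and let $\mathfrak n=(\varpi)$ with $\varpi$ totally positive. We write $\mathrm{Cyc}(y,\mathfrak n)$ for the set of submodules of $y$ isomorphic to $O/\mathfrak n$. For $N$ in this set, $y/N$ has a principal polarization which pulls back to $\varpi$ times that of $y$. Averages and proportions over $\mathrm{Cyc}(y,\mathfrak n)$ are written $\mathbb E_{\mathfrak n}$ and $\mathbb P_{\mathfrak n}$.

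Good integral models of Shimura varieties, such as those of [Va], make it possible to reduce points, subvarieties and Hecke correspondences modulo primes, and then to ask where the isogeny class of a reduced point lies. The closure of an algebraic point and the closure of a hypersurface have complementary dimensions in the model. One therefore expects the Hecke translates of the first to meet the second in infinitely many fibres. We prove this for $\mathcal M$.

**1.2. Definitions.** **1)** Let $D\subset\mathcal M_K$ be a non-empty hypersurface, with Zariski closure $\mathcal D$ in $\mathcal M_{O_K}$. Let $A$ be a $g$-dimensional abelian variety over $K$ with $F\subset\mathrm{End}^0(A)$. A prime $v$ of good reduction of $A$ is *exceptional* if the geometric reduction $\bar A_v$ is $F$-linearly isogenous to a geometric point of $\mathcal D$ above $v$.

**2)** We norm $\Omega_\sigma(y)$ by the Hodge metric of the polarization if $v$ is archimedean, and by the differentials of the semistable model if $v$ is finite. For a Hilbert modular form $f$ we put
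$$\lambda_v(y)=-\log\|f(y)\|_v .$$
We call $f$ *invariant* if no $\lambda_v(y)$ depends on the choice of the principal polarization of $y$.

The principal polarizations of $y$ are the multiples $\epsilon\theta$ of one of them by totally positive units. So for any $f$ the product $\prod_\epsilon f(y,\epsilon\theta)$, with $\epsilon$ taken modulo squares, is invariant.

**1.3. Basic notations.** Until the end of §5, $f$ is a non-constant invariant form over $K$, with zero locus $D$, and $A\in\mathcal M(K)$. We say that $A$ *avoids* $D$ if no point of $D(\overline{\mathbb Q})$ is isogenous to $A$.

The letter $\mathfrak l$ denotes a narrowly principal ideal whose norm $\ell$ is a large prime. Let $\mathcal L(L)$ be the set of those $\mathfrak l$ with $L/2\le\ell\le L$. It has $\gg L/\log L$ elements.

The first two theorems below are local. The third follows from them by the product formula.

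**1.4. Basic Theorem.** *Let $S_1$ be a finite set of primes at which $A$ has good, non-supersingular reduction. There is a finite set $\mathcal Q$ of rational primes with the following property. For every $b\ge1$ there are a narrowly principal ideal $\mathfrak n$ and a constant $C$ such that*
$$\lambda_v\big(A/(N_1+N_2)\big)\le C$$
*for all $v\in S_1$, $N_1\in\mathrm{Cyc}(A,\mathfrak n)$ and $N_2\in\mathrm{Cyc}(A,\mathfrak l)$, provided that $q^b\nmid\ell^2-1$ for all $q\in\mathcal Q$.*

**1.5. Basic Theorem.** *Consider finitely many pairs $(A,v)$ such that $A$ avoids $D$, and such that $v$ is archimedean or $A$ has toric or supersingular reduction at $v$. For every $\varepsilon>0$ there are arbitrarily large $L$ with the following property. For all but a proportion $\varepsilon$ of the $\mathfrak l\in\mathcal L(L)$, every pair satisfies*
$$\mathbb E_{\mathfrak l}\,\lambda_v(A/N)\le\varepsilon\log L .$$

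**1.6. Main Theorem.** *For every $A$ and every $D$ as in 1.2 1), there are infinitely many exceptional primes.*

**1.7. On contents.** In §2 we collect facts on heights, frames, cusps, special subvarieties and Hecke operators. In §3 we prove a counting result over $\mathbb R$ and $\mathbb Q_p$ at once. It says that if an analytic function is very small at a rational point, then, with few exceptions, it is very flat along an algebraic curve through that point.

In §4 we prove 1.4 by showing that the Frobenius conjugates of a Hecke translate cannot all be close to $D$. In §5 we prove 1.5. At archimedean and supersingular places we combine §3 with the Ax–Lindemann theorem, and at toric places we use $q$-expansions. In §6 we prove 1.6 and give examples.

**1.8. More on literature.** The analogue of 1.6 for $g=1$ is the theorem of Charles [Ch]. Shankar and Tang [ST] treated certain unions of compact Hirzebruch–Zagier curves for $g=2$, and [SSTT] treats special divisors of GSpin Shimura varieties. These proofs turn proximity to the divisor into the existence of an extra endomorphism or isogeny, which is impossible for a general $D$. A conjecture of the same kind in characteristic $p$ is stated in [GHS], and related integrality questions are raised in [Ji].

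Comparing height growth with local contributions is the strategy of [Ch] and [ST]. Lemma 2.2 is a case of computations in [Au] and [ST]. Our §3 is a variant of Habegger's theorem on approximations [Ha], built on [BP], [PW] and [CCL]. We need a variant because [Ha] is real and requires a polynomially bounded structure. The use of high powers of Frobenius in §4 goes back to Boxall [Bo], and 1.4 is in the spirit of the Tate–Voloch conjecture [Sc]. Deducing equidistribution from a spectral gap is as in [COU].

## §2. Preliminaries

This section is standard, apart from the form in which the estimates are stated.

**2.1. Conventions.** The letters $C$ and $c$ denote large and small positive constants which may change from line to line. They never depend on $L$, $\mathfrak l$ or $N$. We enlarge $K$ freely. Algebraic statements over $\mathbb C$ are transferred to $\mathbb C_v$ by an abstract isomorphism of fields.

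We use the following Łojasiewicz inequality [JKS]. If polynomials $J_0,\dots,J_M$ over $\mathbb C_v$ have common zero set $V$ in an affine space, then
$$\min\{1,\mathrm{dist}(x,V)\}^{C}\le(2+|x|)^C\max_j|J_j(x)|. \tag{1}$$
If $V$ is empty, the left side is $1$ and this is the Nullstellensatz.

**2.2. Heights.** Let $h(y)$ be the normalized arithmetic degree of the normed line $\bigotimes\Omega_\sigma(y)^{k_\sigma}$. Take a finite $\mathrm{Gal}(\overline{\mathbb Q}/K)$-stable family of points outside $D$. The product formula gives
$$\text{average of }h=\sum_v d_v\cdot(\text{average of }\lambda_v). \tag{2}$$

**Lemma.** *For fixed $y$ we have $\mathbb E_{\mathfrak l}\,h(y/N)\ge\frac{\sum k_\sigma}{2g}\log\ell-O(1)$.*

*Proof:* Let $\mathfrak l=(\varpi)$, let $\beta:y\to y/N$ be the isogeny, and take $0\ne\alpha\in\Omega_\sigma(y/N)$. The degrees of $\Omega_\sigma(y/N)$ and $\Omega_\sigma(y)$ differ by $\sum_wd_w\log(\|\beta^*\alpha\|_w/\|\alpha\|_w)$, where $w$ runs over the places of a field of definition.

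At archimedean $w$ the ratio is $|\sigma\varpi|_w^{1/2}$, and these places contribute $\frac1{2g}\log\ell$. At finite $w\nmid\ell$ the ratio is $1$.

At $w\mid\ell$ the formal group of $y[\mathfrak l^\infty]$ has dimension one. The ratio is at least $\prod|x|_w$, where $x$ runs over the parameters of the non-zero points of $N$ lying in this formal group. The product of these quantities over all $N$ is $|\ell|_w$. So the average loss is at most $(\log\ell)/(\ell+1)$. ∎

**2.3. Frames.** A *frame* $e$ of $y$ consists of a basis of each $H_\sigma(y)$ whose first vector spans $\Omega_\sigma(y)$. Let $\mathcal P\to\mathcal M_K$ be the space of frames, and put $G=\prod_\Sigma GL_2$. We view $f$ as a function on $\mathcal P$.

The Gauss–Manin connection and the Kodaira–Spencer isomorphism trivialize the tangent bundle of $\mathcal P$ by an action of $\mathrm{Lie}\,G$. Thus each $x\in\mathcal P$ gives an isomorphism $\mathsf h\mapsto x\cdot\mathsf h$ from the formal neighbourhood of $1\in G$ to that of $x$. Horizontal transport carries the frame of $x\cdot\mathsf h$ to $e\mathsf h$, where $e$ is the frame of $x$. The Taylor coefficients of $\mathsf h\mapsto f(x\cdot\mathsf h)$ are regular functions of $x$.

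Let $U\to\mathcal P_{\mathbb C_v}$ be étale, with $U$ closed in an affine space. For $x\in U(\mathbb C_v)$ put $[x]=2+|x|$. Our vector fields and the dual differential forms have polynomial coefficients. So Cauchy's estimates and the inverse function theorem give the following.

**2.3.1.** The map $\mathsf h\mapsto x\cdot\mathsf h$ converges for $|\mathsf h-1|\le[x]^{-C}$. If $|x-x'|\le[x]^{-2C}$, then $x=x'\cdot\mathsf h$ with $|\mathsf h-1|\le[x]^C|x-x'|$.

**2.4. Cusps.** For $y\in\mathcal M(\mathbb C)$ and $a\in H_1(y,\mathbb Q)$ put $\mathrm{Nm}_y(a)=\prod_\sigma\|a\|_\sigma^2$. Define
$$Y(y)=1+\max_{0\ne a\in H_1(y,\mathbb Z)}\mathrm{Nm}_y(a)^{-1/g}.$$
By reduction theory, finitely many lattices $\Lambda_i\subset F^2$ and a Siegel set
$$\mathfrak S=\{\tau:\ |\mathrm{Re}\,\tau_\sigma|\le C,\ \ \mathrm{Im}\,\tau_\sigma\ge c,\ \ \mathrm{Im}\,\tau_\sigma\le C\,\mathrm{Im}\,\tau_{\sigma'}\}$$
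represent every $y$ as a pair $(\Lambda_i,\tau)$. Then $Y(y)\asymp\mathrm{Im}\,\tau_\sigma$. In the standard frame, $f$ is a Fourier series
$$f_i(\tau)=\sum a_\nu e^{2\pi\sqrt{-1}\,\mathrm{Tr}(\nu\tau)},$$
in which $\nu$ is zero or totally positive. We need two facts.

**2.4.1.** The restriction of $f_i$ to a Siegel set is definable in $\mathbb R_{\mathrm{an,exp}}$. Indeed, the uniformization map is definable there [KUY], and $f_i^2\prod d\tau_\sigma^{k_\sigma}$ is the pull-back of an algebraic tensor.

**2.4.2.** One can choose $U$ with the following property. Change the standard frame of $(\Lambda_i,\tau)$ by a matrix which, together with its inverse, is bounded by $T\ge2$. Then the resulting point lifts to some $x\in U$ with $[x]\le T^Ce^{CY}$. To see this, cover a toroidal compactification of a neat cover by finitely many affine opens. Its boundary coordinates are exponentials $e^{2\pi\sqrt{-1}\,\mathrm{Tr}(\nu\tau)}$, and the standard frame extends across the boundary [Ra].

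**2.4.3. Lemma.** *For fixed $y$ we have $\mathbb P_{\mathfrak l}(Y(y/N)>t)\ll t^{-g}$. In particular $\mathbb E_{\mathfrak l}Y^{3/2}=O(1)$.*

*Proof:* Let $\Lambda\subset\Lambda_N$ be the lattices of $y$ and $y/N$. For $a\in\Lambda_N$ we have $\varpi a\in\Lambda$ and $\mathrm{Nm}_{y/N}(a)=\mathrm{Nm}_y(\varpi a)/\ell$. If $0\neq a\in\Lambda$, this is $\gg\ell$. If $a\notin\Lambda$, then $\varpi a$ determines $N$. Finally, $\Lambda$ has $O(X)$ non-zero vectors with $\mathrm{Nm}_y\le X$, up to units. Take $X\asymp\ell t^{-g}$. ∎

**2.5. Special subvarieties.** By the Ax–Lindemann theorem [KUY], a non-constant germ of algebraic curve in $\mathbb H^g$ which maps into $D$ maps into a weakly special subvariety $Z\subset D$.

Let $Z$ be weakly special of positive dimension, and let $M$ be the derived group of its generic Mumford–Tate group. The Galois group permutes transitively the projections of $M_{\overline{\mathbb Q}}$ to the factors of $\prod_\Sigma SL_2$. So they are all onto. By Goursat's lemma, $M_{\overline{\mathbb Q}}$ is a product of diagonally embedded copies of $SL_2$, indexed by the blocks of a partition of $\Sigma$. The blocks are permuted transitively, so $M$ is $\mathbb Q$-simple. Hence $Z$ is special [Mo, 4.3]. In particular there are only countably many such $Z$.

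Let $R_Z$ be the commutant of $M$ in the endomorphisms of the lattice. Then $R_Z\otimes\mathbb C$ is a product of matrix algebras, one for each block, and its centralizer in $\prod SL_2$ is $M$. Therefore $Z$ is the image of the set of $\tau$ whose Hodge filtration is preserved by $R_Z$. We fix a $\mathbb Z$-basis of $R_Z$. It acts on each $z\in Z$ by endomorphisms of bounded Rosati norm.

**2.5.1. Lemma.** *Let $Z\subset D$, and let $x\in U(\mathbb C_v)$ lie over $z\in Z$, with frame $e$. Suppose that the matrices of the basis of $R_Z$ in the frame $e$ are bounded by $T\ge2$. Suppose that $|\mathsf h-1|\le(T[x])^{-C}$ and that $R_Z$ preserves the span of the first vectors of $e\mathsf h$. Then $f(x\cdot\mathsf h)=0$.*

*Proof:* Let $V\subset G$ be the subvariety defined by the condition on $R_Z$. By the description of $Z$, the series $f(x\cdot\mathsf h)$ vanishes on the formal completion of $V$ at $1$.

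Let $t_\sigma$ be the slope of the first column of $\mathsf h_\sigma$, and choose one $\sigma_0$ in each block. The matrix units of $R_Z\otimes\mathbb C_v$ give triangular isomorphisms $H_{\sigma_0}\to H_\sigma$ which, with their inverses, are $O(T)$. So $V$ is given near $1$ by equations $t_\sigma=m_\sigma(t_{\sigma_0})$, where $m_\sigma$ is a Möbius map fixing $0$ with coefficients $O(T^C)$. Hence $\mathsf h$ lies on an analytic disc in $V$ through $1$, inside the domain of convergence in 2.3.1. ∎

**2.6. The spectral gap.** We use two probability spaces $(X,\mu)$.

- The first is $GL^+(O\oplus\mathfrak d^{-1})\backslash\mathbb H^g$, with the hyperbolic metric.
- The second is a union of fibres of the reduced norm from $B^\times\backslash B^\times_f/K^pO_p^\times$ to the narrow class group. Here $B$ is a totally definite quaternion algebra over $F$, the group $K^p$ is a level away from $p$, and the metric comes from right multiplication by $B_p^\times$.

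By [GJ] and the Jacquet–Langlands correspondence, the operator $\mathbb E_{\mathfrak n}$ has norm $\ll|O/\mathfrak n|^{-1/5}$ on the orthogonal complement in $L^2(X)$ of a finite-dimensional space of bounded functions. That space comes from one-dimensional representations. In the second case $\mathfrak n$ is taken prime to $p$ and to the level.

Let $\mathcal E\subset X$, and let $\mathcal E^\rho$ be its $\rho$-neighbourhood. For $y$ in a fixed compact set and $0<\rho<1$ we claim that
$$\mathbb P_{\mathfrak n}(y/N\in\mathcal E)\ll\mu(\mathcal E^\rho)+|O/\mathfrak n|^{-1/5}\rho^{-3g/2}. \tag{3}$$
Indeed, on the ball of radius $\rho$ about $y$, the function $\mathbb E_{\mathfrak n}1_{\mathcal E^\rho}$ is at least the left side. This ball has measure $\gg\rho^{3g}$. Pairing with its characteristic function gives (3).

## §3. On rational points at which an analytic function is small

Here *definable* means definable in $\mathbb R_{\mathrm{an,exp}}$ if $\mathbb Q_v=\mathbb R$, and subanalytic if $\mathbb Q_v=\mathbb Q_p$. The unit cube is $[-1,1]^n$ or $\mathbb Z_p^n$. The parameter $T$ is large.

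**3.1. Lemma.** *For $m\ge1$ and $\varepsilon>0$ there are $\delta$ and $\kappa$ with the following property. Let $(Z_b)$ be a definable family of subsets of dimension $<m$ of the unit cube in $\mathbb Q_v^m$. The rational points of height $\le T$ within $T^{-\kappa}$ of $Z_b$ lie on $O(T^\varepsilon)$ hypersurfaces of degree $\le\delta$, uniformly in $b$. These hypersurfaces have integer coefficients of size $\le T^C$.*

*Proof:* For $m=1$ the sets $Z_b$ have bounded cardinality, and we take $\delta=1$ and $\kappa=3$.

Let $m\ge2$. Let $s$ be the number of monomials of degree $\le\delta$ in $m$ variables. List the monomials in $m-1$ variables by increasing degree. Let $e$ be the sum of the degrees of the first $s$ of them, and let $r$ exceed these degrees. Then $m\delta s/e\to0$ as $\delta\to\infty$.

By [PW, §5] and [CCL, §3], the set $Z_b$ is covered by the images of $O(1)$ maps defined on subsets of the unit cube of $\mathbb Q_v^{m-1}$. These maps have $C^r$-norm at most $1$, and their Taylor remainders of order $r$ are uniformly $O(|t-t'|^r)$.

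Take $s$ points in the image of a cube of side $\rho$. By Taylor expansion, the determinant of our $s$ monomials at these points is $O(\rho^e)$, as in [BP]. For rational points of height $\le T$ within $T^{-\kappa}$ of them, it is $O(\rho^e+T^{-\kappa})$. It is also a rational number of height $O(T^{m\delta s})$. So it vanishes if $\kappa=m\delta s+1$ and $\rho=cT^{-m\delta s/e}$.

Hence each of the $O(\rho^{1-m})$ cubes contributes one hypersurface. Cramer's rule bounds its coefficients. Now take $\delta$ large. ∎

**3.2. Arcs.** Let $W$ be a definable open subset of the unit cube in $\mathbb Q_v^n$, and let $\Phi:W\to K_v$ be definable and analytic. Call $\gamma\in\mathbb Q^n$ *$T$-tame* if it satisfies three conditions:

- its height is at most $T$;
- the ball of radius $1/T$ about $\gamma$ lies in $W$;
- on this ball, $\Phi$ is given by a series which converges and is bounded by $T$ on the corresponding polydisc of $\mathbb C_v^n$.

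A *$(\delta,H)$-arc* through $\gamma$ is a germ of curve $\mathsf c(s)$ with $\mathsf c(0)=\gamma$ and $\mathsf c_i(s)=\gamma_i+s$ for some $i$. It is required to be cut out by $n-1$ integer polynomials of degree $\le\delta$ with coefficients of size $\le H$, whose Jacobian determinant in the other $n-1$ coordinates is non-zero at $\gamma$.

**3.3. Proposition.** *For every $\varepsilon>0$ there is $\delta$ such that the following holds for every $M$, with a constant $C$ depending on $M$. All but $T^\varepsilon$ of the $T$-tame points $\gamma$ lie on a $(\delta,T^C)$-arc $\mathsf c$ with*
$$|(\Phi\circ\mathsf c)^{(j)}(0)|\le T^C|\Phi(\gamma)|^{2^{-j}}\qquad(0\le j\le M). \tag{4}$$

*Proof:* Take $\delta$ and $\kappa$ from 3.1, for all $m\le n$ and for $\varepsilon'=\varepsilon/(n+1)$. They do not depend on $M$.

A *system of rank $r$* consists of $r$ integer polynomials $P_1,\dots,P_r$ of degree $\le\delta$ and size $\le T^C$, together with a choice of $r$ coordinates. Let $\Delta$ be the Jacobian determinant in these coordinates. The other $m=n-r$ coordinates are called free. A point belongs to the system if all $P_i$ vanish there and $\Delta$ does not. Every point belongs to the system of rank $0$.

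Fix a system of rank $r<n$. Let $\partial$ be the vector field on its zero set which differentiates in the first free coordinate and fixes the other free coordinates. For a tame point $\gamma$ of the system, the integral curve $\mathsf c$ of $\partial$ is a $(\delta,T^C)$-arc. The number $\Delta(\gamma)$ is rational, non-zero and of height $\le T^C$, so $|\Delta(\gamma)|\ge T^{-C}$. Therefore $\mathsf c$ and $\Phi\circ\mathsf c$ converge and are bounded by $T^C$ for $|s|\le T^{-C}$.

Put $a_j=|\partial^j\Phi(\gamma)|$, and let $C'$ be large. If $a_{j-1}\ge T^{-C'}a_j^2$ for $1\le j\le M$, then (4) holds.

Otherwise $a_{j-1}<T^{-C'}a_j^2$ for some $j$. Choose a coordinate $\xi:K_v\to\mathbb Q_v$, from a fixed basis, with $|\xi\partial^j\Phi(\gamma)|\gg a_j$. Newton's method on $\mathsf c$ gives a $\mathbb Q_v$-point within $T^{-\kappa}$ of $\gamma$ in the set
$$\{x\in W:\ P_i(x)=0,\ \ \Delta(x)\ne0,\ \ \xi\partial^{j-1}\Phi(x)=0,\ \ \xi\partial^j\Phi(x)\ne0\}.$$
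This set is a manifold of dimension $m-1$. As the coefficients of the $P_i$ vary, its projections to the free coordinates form a definable family.

By 3.1, such a point $\gamma$ is a zero of one of $O(T^{\varepsilon'})$ non-zero polynomials $Q$ in the free coordinates. After replacing $Q$ by a suitable iterated partial derivative, we have $Q(\gamma)=0$ and $dQ(\gamma)\ne0$. Adjoining $Q$ gives a system of rank $r+1$ to which $\gamma$ belongs.

After $n$ steps, the tame points for which (4) has not been obtained belong to $O(T^{n\varepsilon'})$ systems of rank $n$. By Bézout's theorem each of these has at most $\delta^n$ points. ∎

## §4. Proof of 1.4

In 4.1 and 4.2 we show that no long branch of the Hecke tree can lie close to $D$. In 4.3 we show that Frobenius conjugates fill such a branch.

Let $\mathfrak q$ be a prime of $F$ of prime norm $q$. Let $h^+$ be the narrow class number. The *sector* of $N\in\mathrm{Cyc}(z,\mathfrak q^r)$ is the family of points $z/N'$ with $N'\in\mathrm{Cyc}(z,\mathfrak q^r)$ and $N'[\mathfrak q]=N[\mathfrak q]$.

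**4.1. Lemma.** *For some positive multiple $r$ of $h^+$, no sector of level $\mathfrak q^r$ is contained in $D(\mathbb C)$.*

*Proof:* Let $D_r$ be the set of points $z/N$ whose sector of level $\mathfrak q^r$ lies in $D$. It is Zariski closed, because Hecke correspondences are finite. Replacing $z$ by $z/N[\mathfrak q^{h^+}]$ shows that $D_{r+h^+}\subset D_r$.

Suppose that no $D_r$ is empty. The chain stabilizes, so some $y=(\Lambda,\tau)$ lies in all of them. Write $y=z_r/N_r$ accordingly.

*Case 1: infinitely many $z_r$ lie in a compact set.* A proportion $1/(q+1)$ of their Hecke translates of level $\mathfrak q^r$ lies in $D$. This contradicts (3), since $\mu(D^\rho)\to0$ as $\rho\to0$.

*Case 2: $Y(z_r)\to\infty$.* Let $\Lambda_r\subset\Lambda$ be the lattice of $z_r$, and let $\langle\,,\rangle:\Lambda\times\Lambda\to\mathfrak d^{-1}$ be the polarization of $y$. There are non-zero $a_r\in\Lambda_r$ with $\mathrm{Nm}_y(a_r)=o(q^r)$. For $b\in\mathfrak q^{1-r}\mathfrak d$ put
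$$u_b(a)=a+b\langle a,a_r\rangle a_r .$$
Since $\langle\Lambda_r,\Lambda_r\rangle=\mathfrak q^r\mathfrak d^{-1}$, the map $u_b$ is an automorphism of $\Lambda_r$ congruent to $1$ modulo $\mathfrak q$. So $(u_b\Lambda,\tau)$ lies in the sector. Hence $f$ vanishes at $(\Lambda,u_b^{-1}\tau)$.

Write $u_b=\exp(\sum t_\sigma n_\sigma)$. Here $t_\sigma=\sigma(b)\|a_r\|_\sigma^2$, and $n_\sigma$ is a nilpotent element of norm one depending only on $r$. As $b$ varies, $t$ runs over a lattice of covolume $\asymp q^{-r}\mathrm{Nm}_y(a_r)$, which tends to $0$. This lattice is a diagonal rescaling of a fractional ideal. By the unit theorem and the finiteness of the class group, such lattices stay in a compact set up to homothety. So they become dense in $\mathbb R^g$.

Pass to a subsequence along which the $n_\sigma$ converge. In the limit, $f$ vanishes at $\exp(\sum t_\sigma n_\sigma)\tau$ for all real $t$. This is a totally real submanifold of $\mathbb H^g$ of dimension $g$. So $f=0$, a contradiction. ∎

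**4.2. Corollary.** *Let $r$ be as in 4.1, and let $v\nmid q$ be finite. There is $C$ such that every sector of level $\mathfrak q^r$ with good reduction at $v$ contains a point with $\lambda_v\le C$.*

*Proof:* Let $p$ be the residue characteristic. After multiplication by a power of $p$, the form $f$ is a section of a symmetric power of the Hodge bundle on the flat part of $\mathcal M_{O_{K_v}}$. By Gauss's lemma this integral structure gives the norm of 1.2.

Pass to the finite étale cover which trivializes the $\mathfrak q^r$-torsion. By 4.1, the pull-backs of $f$ along the members of a sector have no common zero on the generic fibre. The cover is of finite type, so the ideal generated by their coordinates contains a power of $p$. ∎

**4.3. End of the proof of 1.4.** Let $v\in S_1$, and let $\pi_v$ be the Frobenius endomorphism of the reduction of $A$. Since the reduction is not supersingular, $F(\pi_v)$ is a CM quadratic extension of $F$, and no power of $\pi_v$ lies in $F$.

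Choose a prime $\mathfrak q_v$ of prime norm $q_v$ which is inert in $F(\pi_v)$. We take the $q_v$ distinct and large. In particular they are unramified in $F$ and prime to $S_1$, and $O[\pi_v]$ is maximal at $\mathfrak q_v$. Put $\mathcal Q=\{q_v\}$ and $\mathfrak n=\prod\mathfrak q_v^m$, where $m$ is a large multiple of $h^+$.

Fix $v$ and drop it from the notation. Write $N_1+N_2=N+N''$, where $N$ is the $\mathfrak q$-part. The $\mathfrak q$-adic Tate module is free of rank one over $\mathbb Z_{q^2}$. The group $\mathbb Z_{q^2}^\times/\mathbb Z_q^\times$ acts simply transitively on its lines. For $j\ge1$, the $j$-th congruence subgroup of this group is procyclic, and its orbits are the classes of lines modulo $q^j$. The image of $\pi$ in this group has infinite order.

Put
$$n=(q+1)\,\ell(\ell^2-1)\prod_{q'\in\mathcal Q,\ q'\ne q}q'^{\,3m}(q'^2-1).$$
Then $\pi^n$ fixes $N''$. The $q$-adic valuation of $n$ is bounded in terms of $b$, independently of $m$ and $\ell$. So the closure of the group generated by $\pi^n$ contains the $j$-th congruence subgroup, for a multiple $j$ of $h^+$ which is independent of $m$ and $\ell$.

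Take $m\ge j+r$, with $r$ as in 4.1. Put $z=A/(N[\mathfrak q^{m-r}]+N'')$. Every point in the sector of $N/N[\mathfrak q^{m-r}]\in\mathrm{Cyc}(z,\mathfrak q^r)$ is then conjugate to $A/(N+N'')$ under the decomposition group at $v$. So $\lambda_v$ is constant on this sector, and 4.2 bounds it. ∎

## §5. Proof of 1.5

We fix one pair $(A,v)$, except in 5.4 and 5.7. Toric places are treated in 5.1. From 5.2 on, $v$ is archimedean or supersingular.

**5.1. Toric places.** We may assume that the torus is split. By Mumford's construction [Ra], $A$ is given by a multiplicative map $\nu\mapsto\mathbf q(\nu)$ from a fractional ideal to $K_v^\times$. Write $\mathrm{ord}=-\log|\cdot|_v$. Then $\mathrm{ord}\,\mathbf q(\nu)=\mathrm{Tr}(\alpha\nu)$ with $\alpha$ totally positive, and
$$\lambda_v(A)=\mathrm{ord}\sum a_\nu\mathbf q(\nu)+O(1).$$
The Fourier coefficients $a_\nu\in K$ have bounded denominators.

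Choose the generator $\varpi$ of $\mathfrak l$ so that all its conjugates are $\asymp\ell^{1/g}$. One quotient $A/N$ has parameter $\nu\mapsto\mathbf q(\varpi\nu)$. The other $\ell$ quotients have parameters $\mathbf q'$ with $\mathbf q'(\varpi\nu)=\mathbf q(\nu)$. The terms of the series then have orders
$$\mathrm{ord}\,a_\nu+\mathrm{Tr}(\alpha\nu\varpi)\qquad\text{and}\qquad\mathrm{ord}\,a_\nu+\mathrm{Tr}(\alpha\nu/\varpi)$$
respectively.

Compare with one index $\nu_0$ for which $\mathrm{ord}\,a_{\nu_0}$ is least. In both cases, for large $\ell$, the least order is attained within a finite set of indices which does not depend on $\mathfrak l$. It is $O(\ell^{1/g})$ in the first case and $O(1)$ in the second.

The least order is attained only once, unless $\varpi$ lies on one of finitely many real algebraic hypersurfaces. This excludes $O(L^{1-1/g})$ ideals $\mathfrak l\in\mathcal L(L)$. For all the others, $\mathbb E_{\mathfrak l}\lambda_v=O(1)$.

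**5.2. Uniformization.** Put $H=H^1_{dR}(A)\otimes K_v$, with Hodge subspace $\Omega$ and a fixed frame $e$. We define a $\mathbb Q$-algebra $\mathfrak E\subset\mathrm{End}(H)$ as follows.

- If $v$ is archimedean, we assume $K_v=\mathbb C$ and put $\mathfrak E=\mathrm{End}\,H^1(A(\mathbb C),\mathbb Q)$.
- If $v$ is supersingular, $\mathfrak E$ is the image of $\mathrm{End}^0(\bar A_v)$ under the crystalline comparison [BO]. In this case we put $Y=1$.

The *size* of $\varphi\in\mathfrak E$ is the height of its coordinates in a fixed basis. Let $o(\varphi):\Omega\to H/\Omega$ be the induced map. It vanishes exactly when $\varphi$ comes from a geometric quasi-endomorphism of $A$.

The centralizer $B$ of $F$ in $\mathfrak E$ is a quaternion algebra over $F$. The frame $e$ identifies $(B\otimes K_v)^\times$ with $G(K_v)$. The kernel $E$ of $o$ on $B$ is $F$ or a CM quadratic extension of $F$.

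We now define finitely many maps $\Theta_i$ from open subsets of $(B\otimes\mathbb Q_v)^\times$ to $\mathcal P(K_v)$. In both cases $\Theta_i(\gamma)$ has cohomology $H$, Hodge subspace $\gamma\Omega$ and frame $\gamma e$.

In the archimedean case, $\Theta_i(\gamma)$ has the lattice $\Lambda_i$ of 2.4. Its domain consists of the $\gamma$ for which $\gamma\Omega$ lies in an open Siegel set slightly larger than $\mathfrak S$.

In the supersingular case, the domain is the compact open group $J$ of $O$-linear automorphisms of $\bar A_v[p^\infty]$. Let $\bar A_i$ run over the finitely many principally polarizable RM varieties which are prime-to-$p$ isogenous to $\bar A_v$, and fix such isogenies. Then $\Theta_i(\gamma)$ is the Serre–Tate lift of $\bar A_i$ with $p$-divisible group $A[p^\infty]$, where the identification of special fibres is twisted by $\gamma$. The polarization lifts, because $\gamma$ changes it only by an element of $O_p^\times$.

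The Betti and crystalline identifications are horizontal. Hence
$$\Theta_i(\gamma\mathsf h)=\Theta_i(\gamma)\cdot\mathsf h\qquad\text{for }\mathsf h\text{ near }1. \tag{5}$$

Each $A/N$, with $N\in\mathrm{Cyc}(A,\mathfrak l)$ and $\mathfrak l\in\mathcal L(L)$, is isomorphic as an RM variety to some $\Theta_i(\gamma)$ with $\gamma\in B^\times$ of size $\le L^C$. To see this, note that $\gamma$ or its inverse may be chosen with bounded denominator and with reduced norm generating $\mathfrak l$ times one of finitely many ideals. Balance this norm by a unit. The bound then follows from the definiteness of $B$ in the supersingular case, and from the condition $\gamma\Omega\in\mathfrak S$ in the archimedean case.

**5.2.1. Slices.** For a non-zero right $E$-linear form $\chi:B\to E$, let $\Pi_\chi=\{\chi=1\}$. This is an affine space over $\mathbb Q$. Finitely many $\chi$ suffice to replace each $\gamma$ above by $\gamma\chi(\gamma)^{-1}$, in a bounded part of a slice, without changing the RM variety.

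- In the archimedean case, right multiplication by $E^\times$ preserves $\gamma\Omega$. By compactness, one of finitely many $\chi$ satisfies $|\chi(\gamma)_\sigma|\ge c|\gamma_\sigma|$ for all $\sigma$.
- In the supersingular case, an open subgroup of $E_p^\times$ acts on $A[p^\infty]$. By the compactness of $J$, one of finitely many $\chi$ sends $\gamma$ into this subgroup.

Put $\Phi=f\circ\Theta_i$ on such a bounded part, in rational affine coordinates which place it in the unit cube. This function is definable, by 2.4.1 or because it is locally analytic on a compact set.

Our points $\gamma$ are $T$-tame for $T=L^C$. The vectors of the frame $\gamma e$ have norms between $L^{-C}$ and $L^C$, so
$$|\Phi(\gamma)|\le L^Ce^{-\lambda_v(A/N)}. \tag{6}$$
Moreover $\Theta_i(\gamma)$ lifts to a point $x\in U$ with $[x]\le L^Ce^{CY}$, by 2.4.2 or by compactness.

**5.3. Lemma.** *There is $C_0$ with the following property. If $\varphi\in\mathfrak E$ has size $\le T$, with $T\ge2$, and $o(\varphi)\ne0$, then $|o(\varphi)|\ge\exp(-T^{C_0})$.*

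*Proof:* We may assume that $\varphi$ is integral. Let $\dagger$ be the adjoint for the polarization. Since $\Omega$ is Lagrangian, $|o(\varphi^\dagger)|\asymp|o(\varphi)|$. On $H\oplus H$ put
$$s=\begin{pmatrix}0&\varphi\\-\varphi^\dagger&0\end{pmatrix},\qquad t=(1+as)(1-as)^{-1}.$$
Here $a$ is a bounded positive integer for which $1-as$ is invertible. If $v$ is finite, we take $a$ to be a fixed high power of $p$.

The element $t$ is symplectic and has size $\le T^C$. The Lagrangian $t(\Omega\oplus\Omega)$ differs from $\Omega\oplus\Omega$, and their distance is at most $T^C|o(\varphi)|$.

As in 5.2, this Lagrangian is the Hodge subspace of a point $y'$ near $y=A\times A$, in a Siegel moduli scheme of fixed level prime to $v$. The period map is a local isomorphism. So if $|o(\varphi)|\le T^{-C}$, then
$$0<\mathrm{dist}(y,y')\le T^C|o(\varphi)|.$$

The point $y'$ is related to $y$ by an isogeny of degree $\le T^C$. It is therefore defined over an extension of degree $\le T^C$. Its Faltings height, and hence its Weil height, is $O(\log T)$ [Fa]. Liouville's inequality now gives $\mathrm{dist}(y,y')\ge\exp(-T^C)$. ∎

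Call $L$ *$(C_1,\eta)$-good* if every $\varphi\in\mathfrak E$ of size $\le L^{C_1}$ with $|o(\varphi)|\le\exp(-L^\eta)$ satisfies $o(\varphi)=0$.

**5.4. Lemma.** *Let $C_1\ge1$ and $0<\eta<1$. There are arbitrarily large $L$ which are $(C_1,\eta)$-good for finitely many given pairs $(A,v)$ at once.*

*Proof:* Take one $C_0\ge1$ for all pairs. Put $a=2C_0C_1/\eta$ and $L_i=L^{a^i}$ for $1\le i\le r$, where $r$ exceeds the sum of the dimensions of the algebras $\mathfrak E$.

Fix a pair. For each $i$ such that $L_i$ is not good, choose a witness $\varphi_i$. We claim that for large $L$ the $\varphi_i$ are linearly independent modulo $\ker o$. This proves the Lemma, because fewer than $r$ indices then fail for some pair.

Suppose that they are dependent. Cramer's rule gives a relation $\sum n_io(\varphi_i)=0$ with integers $n_i$ of size $\le L^C$. For the least $i$ with $n_i\ne0$ we get
$$|o(\varphi_i)|\le L^C\exp(-L_i^{a\eta})=L^C\exp(-L_i^{2C_0C_1}).$$
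This contradicts 5.3. ∎

**5.5. Key Proposition.** *There is $C_1$ with the following property. Let $0<\eta<1$, and let $L$ be large and $(C_1,\eta/2)$-good. Then for all but $O(L^{1/2})$ ideals $\mathfrak l\in\mathcal L(L)$,*
$$\lambda_v(A/N)<L^\eta\,Y(A/N)\qquad\text{for every }N\in\mathrm{Cyc}(A,\mathfrak l). \tag{7}$$

*Proof:* Fix one map $\Theta_i$ and one slice $\Pi=\Pi_\chi$. Take $T=L^C$ as in 5.2.1. Choose $\varepsilon$ with $T^\varepsilon\le L^{1/2}$, and let $\delta$ be given by 3.3.

**Step 1: the variety of arcs.** Consider triples $(x,\gamma,\mathsf c)$ over $\mathbb C_v$. Here $x\in U$, the element $\gamma\in\Pi$ is invertible, and $\mathsf c$ is an arc in $\Pi$ through $\gamma$, given by equations of degree $\le\delta$ with arbitrary coefficients. We require that the lower left entry of some component of $\gamma^{-1}\mathsf c'(0)$ be non-zero.

Take as further coordinates the inverses of this entry, of the norm of $\gamma$, and of the Jacobian determinant. The triples then form a finite disjoint union $\mathcal V$ of affine varieties. By 2.3 the functions
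$$J_j=\frac{d^j}{ds^j}\,f\big(x\cdot\gamma^{-1}\mathsf c(s)\big)\Big|_{s=0}$$
are regular on $\mathcal V$. Choose $M$ such that $J_0,\dots,J_M$ generate the ideal of all the $J_j$. Let $\mathcal V_0$ be their zero set.

At a point of $\mathcal V_0$, the Hodge filtration of $x\cdot\gamma^{-1}\mathsf c(s)$ traces a non-constant algebraic germ which maps into $D$. By 2.5, $x$ lies over a special subvariety $Z\subset D$ of positive dimension. There are countably many $Z$, and $\mathbb C_v$ is uncountable. So each irreducible component of $\mathcal V_0$ maps to a single $Z$, and finitely many $Z$ suffice.

**Step 2: a nearby special subvariety.** Apply 3.3 with this $M$. Suppose that $y=A/N$ violates (7) and that its point $\gamma$ lies on an arc $\mathsf c$ satisfying (4). We derive a contradiction. All exponents $C$ in the size bounds below are independent of $\eta$, and we take $C_1$ larger than all of them.

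The element $u=\gamma^{-1}\mathsf c'(0)\in B$ is non-zero and has size $\le L^C$. It does not lie in $E$, since otherwise $0=\chi(\mathsf c'(0))=\chi(\gamma)u=u$. As $L$ is good, $|o(u)|>\exp(-L^{\eta/2})$.

Let $x\in U$ lift $\Theta_i(\gamma)$. Then $(x,\gamma,\mathsf c)$ is a point of $\mathcal V$ with coordinates bounded by $\exp(CY+2L^{\eta/2})$. By (5), its values $J_j$ are the derivatives in (4). By (6), those with $j\le M$ are at most $L^C\exp(-2^{-M}L^\eta Y)$.

Inequality (1) now gives a point of $\mathcal V_0$ within $\exp(-cL^\eta Y)$. Let $x'$ be its first coordinate. It lies over a point $z$ of one of our finitely many $Z$. By 2.3.1,
$$x=x'\cdot\mathsf h,\qquad|\mathsf h-1|\le\exp(-cL^\eta Y). \tag{8}$$

**Step 3: the contradiction.** Let $\varphi$ belong to the fixed basis of $R_Z$. Transport it horizontally from $z$ to $y$, and so to $H$. We obtain an element $\tilde\varphi\in\mathfrak E$ of size $\le L^C$, for the following reasons.

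- In the archimedean case, $\tilde\varphi$ preserves the lattice $\Lambda_i$ and has bounded norm for the Hodge metric of $z$. This metric is comparable with that of $A$ up to a factor $L^C$.
- In the supersingular case, $z$ and $y$ have the same reduction $\bar A_i$. So $\tilde\varphi$ is an endomorphism of $\bar A_i$ of bounded Rosati norm.

The matrix of $\varphi$ in the frame of $x'$ is bounded by $L^C$, and $\varphi$ preserves the Hodge subspace of $z$. By (8),
$$|o(\gamma^{-1}\tilde\varphi\gamma)|\le\exp(-cL^\eta).$$
As $L$ is good, this quantity is zero. Thus $R_Z$ preserves the Hodge subspace $\gamma\Omega$ of $y$. Lemma 2.5.1 gives $f(x)=0$, which is impossible because $A$ avoids $D$.

**Step 4: counting.** So every $\gamma$ coming from a violation of (7) is one of the exceptions in 3.3. Hence the violating points $A/N$ fall into $O(L^{1/2})$ isomorphism classes.

Suppose that one class occurs for two ideals $\mathfrak l\ne\mathfrak l'$. Let $\Lambda$, $\Lambda_N$ and $\Lambda_{N'}$ be the period lattices of $A$ and of the two quotients. Then $a\Lambda_N=\Lambda_{N'}$ for some $a\in E^\times$. So $\Lambda_N$ equals $a^{-1}\Lambda$ locally at $\mathfrak l$.

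If $E=F$, this is impossible, because the index $\ell$ is not a square. If $E$ is a CM field, then $\Lambda_N$ is stable under the order $\mathrm{End}_O(A)$. This leaves finitely many possibilities for $A/N$, and they satisfy (7) for large $L$. Thus each violating class accounts for only one $\mathfrak l$. ∎

**5.6. Moderate proximity.** If $v$ is supersingular, put $u=\lambda_v$. If $v$ is archimedean, let $m_i(\tau)$ be the largest absolute value of a term of the series $f_i(\tau)$. Then let $u(y)$ be the maximum of $\log(m_i(\tau)/|f_i(\tau)|)$ over the representations of $y$ in 2.4. Since $e^{-CY}\le m_i\le C$, in both cases
$$|\lambda_v-u|\le CY .$$

**Lemma.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\mathbb P_{\mathfrak l}(u>\varepsilon\log\ell)\ll\ell^{-c_\varepsilon}$.*

*Proof:* Put $\mathcal E=\{u>\varepsilon\log\ell\}$ and $\rho=\ell^{-a}$, where $a=\min\{\varepsilon,1/(20g)\}$. By (3) it suffices to show that $\mu(\mathcal E^\rho)\ll\rho^c$.

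*Supersingular case.* Take $X=\coprod_i\mathrm{Aut}_O(\bar A_i)\backslash J/O_p^\times$. This is a space of the second kind in 2.6. On it, $u=-\log|f\circ\Theta_i|+O(1)$.

The function $f\circ\Theta_i$ is locally analytic, and hence Lipschitz. It vanishes on no open set, by (5) and because $B$ spans $\mathrm{Lie}\,G$. So $\mathcal E^\rho\subset\{|f\circ\Theta_i|\le C\rho\}$. By Weierstrass preparation this set has measure $\ll\rho^c$.

*Archimedean case.* For $\tau\in\mathfrak S$, the direction of $\mathrm{Im}\,\tau$ stays in a compact subset of the positive cone. So $m_i(\tau)$ is attained in a fixed finite set of indices, and the remaining terms, divided by $m_i(\tau)$, decay geometrically and uniformly.

The functions $w\mapsto f_i(\tau+w)/m_i(\tau)$ on a small fixed polydisc therefore form a relatively compact family with no zero limit. They are uniformly Lipschitz. By Weierstrass preparation, the sets where they are at most $s$ have volume $\ll s^c$, uniformly in $\tau$.

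The region $Y>\rho^{-1/2}$ has measure $\ll\rho^{g/2}$. Outside it, a hyperbolic distance $\rho$ is a Euclidean distance $O(\rho^{1/2})$. So there $|f_i|\ll\rho^{1/2}m_i$ on $\mathcal E^\rho$.

Tile $\mathfrak S$ by small Euclidean cubes. On each cube, $m_i$ and the density of $\mu$ vary by bounded factors. Hence this part of $\mathcal E^\rho$ has relative measure $\ll\rho^c$ in every cube. Summing over the cubes gives the bound. ∎

**5.7. End of the proof of 1.5.** Choose $0<\eta<1$ smaller than $c_\varepsilon/3$ for all archimedean and supersingular pairs. By 5.4, choose a large $L$ which is $(C_1,\eta/2)$-good for all of them. Discard the ideals $\mathfrak l$ excluded in 5.1 and 5.5. They form a proportion $o(1)$ of $\mathcal L(L)$.

For the remaining $\mathfrak l$, inequality (7) and Hölder's inequality give
$$\mathbb E_{\mathfrak l}\lambda_v\le\varepsilon\log\ell+C\,\mathbb E_{\mathfrak l}Y+L^\eta\,\big(\mathbb E_{\mathfrak l}Y^{3/2}\big)^{2/3}\,\mathbb P_{\mathfrak l}(u>\varepsilon\log\ell)^{1/3}.$$
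By 2.4.3 and 5.6 this is at most $\varepsilon\log L+O(1)$. Since $\varepsilon$ is arbitrary, 1.5 follows. ∎

## §6. Proof of 1.6 and complements

In 6.1 we reduce to the zero locus of a modular form. In 6.2 we prove 1.6, and in 6.3 we give examples and state the limits of the method.

**6.1. Lemma.** *For every hypersurface $D$ there is a non-constant invariant form whose zero locus lies in a finite union of translates of $D$ under Hecke correspondences and changes of polarization.*

*Proof:* We may assume that $D$ is stable under changes of polarization. We use the description of the cohomology in [Fr, Ch. III].

A neat cover of $\mathcal M(\mathbb C)$ has first Betti number zero. So an algebraic line bundle with trivial rational Chern class is torsion. It therefore suffices to find a non-zero effective combination of Hecke translates of $D$ whose class lies in the span of the $c_1(\Omega_\sigma)$. For $g\ge3$ these classes span $H^2$, and $D$ itself will do.

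For $g=2$, the class of $D$ is the sum of such a class and a rational cuspidal class $d$. Let $T_{\mathfrak l}$ be the unnormalized Hecke operator. We need $0$ to lie in the convex hull of the rational vectors $T_{\mathfrak l}d$.

Suppose that it does not. Then there is a real linear form $\xi$ such that $a(\mathfrak l)=\xi(T_{\mathfrak l}d)/\sqrt\ell$ is non-negative and not identically zero. The function $a$ is a linear combination of normalized eigenvalues of cusp forms of weight two. It is bounded [Bl]. Its Dirichlet mean is zero, because the twisted $L$-functions are holomorphic and non-zero at the edge of the critical strip. So its mean square is zero.

By Rankin–Selberg theory, eigenvalue systems which are not twists of each other by narrow class characters are orthogonal on our $\mathfrak l$. Systems which are such twists coincide there, and each system has positive mean square. Hence $a=0$, a contradiction.

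Finally, make the resulting form invariant as in 1.2. ∎

**6.2. Proof of 1.6.** After an isogeny and an extension of $K$, we may assume that $A\in\mathcal M(K)$ and that $A$ is semistable. Indeed, $H_1(A,\mathbb Q)\cong F^2$ contains a self-dual $O$-lattice. At a bad prime the reduction is toric, because $F$ acts on the rational character group of the toric part.

By 6.1 we may assume that $D$ is the zero locus of an invariant form $f$. This replacement creates only finitely many new exceptional primes. If $A$ does not avoid $D$, almost all primes are exceptional. So suppose that $A$ avoids $D$ and that there are only finitely many exceptional primes.

Let $S$ be a finite set of places containing the archimedean places, the bad primes and the exceptional primes. Enlarge $S$ so that, outside it, $\mathcal M$ is smooth and $f$ is integral with divisor supported on $\mathcal D$. Then $\lambda_v(y)=0$ for every $v\notin S$ and every $y$ isogenous to $A$.

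Let $S_1\subset S$ be the set of primes of good, non-supersingular reduction, and let $\mathcal Q$ be as in 1.4. Choose $b$ so large that, for all large $L$, at least half of the $\mathfrak l\in\mathcal L(L)$ satisfy $q^b\nmid\ell^2-1$ for all $q\in\mathcal Q$. This is possible by the prime number theorem in arithmetic progressions. Let $\mathfrak n$ be the ideal given by 1.4.

Apply 1.5, with $\varepsilon<1/2$, to the finitely many pairs $(A/N_1,v)$ with $N_1\in\mathrm{Cyc}(A,\mathfrak n)$ and $v\in S\setminus S_1$. We obtain arbitrarily large $L$ and ideals $\mathfrak l\in\mathcal L(L)$ for which the bounds of 1.4 and 1.5 both hold.

Now apply (2) to the family of all $A/(N_1+N_2)$, and use Lemma 2.2. This gives
$$\frac{\sum k_\sigma}{2g}\log L-O(1)\le\#S\cdot\varepsilon\log L+O(1).$$
For small $\varepsilon$ and large $L$ this is absurd. ∎

**6.3. Complements.** **1)** Let $g=2$. The Jacobians with real multiplication by $O$ that carry an eigenform with a double zero form a curve in $\mathcal M_{\mathbb Q}$. Its components are Teichmüller curves and are not special [Mc]. By 1.6, every abelian surface over a number field with real multiplication by $F$ is isogenous, modulo infinitely many primes, to a point of the reduction of this curve. Taking for $D$ the locus of products of elliptic curves recovers the main theorem of [ST].

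**2)** Let $g=4$. The pull-back of the Schottky form to $\mathcal M$ has positive weight, so it has zeros. Hence, for infinitely many $v$, the reduction $\bar A_v$ is $F$-linearly isogenous to the Jacobian of a curve of compact type on which the whole ring $O$ acts by endomorphisms that are self-adjoint for the theta polarization. For $g=3$, Igusa's form $\chi_{18}$ gives the corresponding statement for the closure of the hyperelliptic locus.

**3)** The proof gives no lower bound for the number of exceptional primes of bounded norm, because its constants depend on $S$ through compactness arguments.

**4)** We expect 1.6 to hold for ample divisors on all Shimura varieties, but we do not prove this. We used that a Frobenius endomorphism with real multiplication either has a central power or has a torus as its centralizer. In higher rank there are intermediate cases, which neither §4 nor §5 covers.
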